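# Brakke regularity and the Gibbons problem with multiplicity for the abelian Higgs model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an entire critical point of the self-dual abelian Higgs energy, with Euclidean energy growth and vortex set in a tube around a codimension-two plane, is two-dimensional. This holds in every dimension and for every multiplicity, and answers a question of De Philippis, Halavati and Pigati. The same is true for ancient solutions of the gradient flow. We then classify ancient solutions with Gaussian density close to one and prove Brakke's regularity theorem for the flow, with $C^{2,\alpha}$ estimates for the zero set that are uniform in the vortex size. The main tool is a version of the weighted monotonicity formula of De Philippis, Gasparetto and Schulze.

## 1. Introduction

Let $n=m+2\ge3$ and write $x=(y,z)\in\mathbb R^2\times\mathbb R^m$. For a complex function $u$ and a real one-form $A$, put
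$$D=d-iA,\qquad F=dA,\qquad w=\tfrac12(1-|u|^2),\qquad e=|Du|^2+|F|^2+w^2,$$
where $|F|^2=\sum_{j<k}F_{jk}^2$. With $\langle\cdot,\cdot\rangle$ the real inner product, the gradient flow of $\frac12\int e$ is
$$\partial_tu=D_jD_ju+wu,\qquad \partial_tA_k=\partial_jF_{jk}+\langle iu,D_ku\rangle. \tag{1.1}$$
All solutions are smooth. We write
$$Q_r(x,t)=B_r(x)\times[t-r^2,t],\qquad d(x,t)=\max(|x|,|t|^{1/2}),$$
$$k_\tau(x)=(4\pi\tau)^{-m/2}\exp(-|x|^2/4\tau).$$
Cylinders in $\mathbb R^m\times\mathbb R$ are denoted by $Q_r^m$.

An **ancient solution** is a solution on $\mathbb R^n\times(-\infty,0]$ with
$$\sup_{R\ge1}\ \sup_{-R^2\le t\le0}R^{-m}\int_{B_R}e(x,t)\,dx<\infty. \tag{1.2}$$
Entire critical points with energy $O(R^{n-2})$ on $B_R$ are examples.

A **planar vortex of degree $N\ge0$** is a static solution which, after a rigid motion and a gauge transformation, is the pullback of a solution on $\mathbb R^2$ of
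$$D_1u+iD_2u=0,\qquad F_{12}=w \tag{1.3}$$
with energy $2\pi N$. By Taubes' theorem [JT], finite-energy solutions of (1.3) have $N\in\mathbb Z$ and are determined up to gauge by their $N$ zeros. Degree zero is the vacuum. For degree one the zero is nondegenerate.

### Previous results

As the vortex size tends to zero, critical points concentrate on stationary integral varifolds (Pigati–Stern [PS]), and solutions of the flow concentrate on integral Brakke flows (Parise–Pigati–Stern [PPS2]).

De Philippis, Halavati and Pigati [DHP] proved that entire critical points of density close to one are planar if $n\le4$, or if they are minimizers. They conjectured a Gibbons-type rigidity at multiplicity one in all dimensions. Nguyen and Wang [NW1] proved this conjecture. They obtained rigidity at density close to one for all $n$, and an Allard theorem with uniform $C^{2,\alpha}$ estimates. Badran [B] classified stable solutions with Euclidean energy growth for $n=3,4$.

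For higher multiplicity, the Gibbons statement is false in the non-magnetic Ginzburg–Landau model, because of the helical solutions of [DDMR]. After stating their conjecture, the authors of [DHP] write: "It is not clear if such rigidity with higher multiplicity should be expected for the energy considered in the present work."

For the flow, a Brakke theorem is known for the scalar Allen–Cahn equation [NW2]. To my knowledge none was known for (1.1), in any dimension.

### Results

**Theorem A (arbitrary multiplicity).** *Suppose an ancient solution satisfies $|u|^2>9/10$ on $\{|y|\ge R_0\}$ for some $R_0$. Then it is a planar vortex of some degree $N\ge0$.*

*In particular, an entire critical point with energy $O(R^{n-2})$, such that $|u(y,z)|\to1$ as $|y|\to\infty$ uniformly in $z$, is two-dimensional.*

We shall see that every ancient solution has a Gaussian density at infinity,
$$\Theta_\infty=\lim_{s\to\infty}\frac1{2\pi}\int k_s(x)\,e(x,-s)\,dx .$$

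**Theorem B (Liouville theorem).** *There is $\delta_0(n)>0$ such that every ancient solution with $\Theta_\infty\le1+\delta_0$ is the vacuum or a planar vortex of degree one.*

A pair solves the **$\varepsilon$-flow** if $(u(\varepsilon x,\varepsilon^2t),\varepsilon A(\varepsilon x,\varepsilon^2t))$ solves (1.1). Its energy density is $e_\varepsilon=|Du|^2+\varepsilon^2|F|^2+\varepsilon^{-2}w^2$.

**Theorem C (Brakke regularity).** *There are $\delta(n)>0$ and $\theta_0(n,\Lambda)>0$ with the following property. Given $\alpha\in(0,1)$ and $\theta_1\in(0,\theta_0]$, there are $\varepsilon_0,r_0,C>0$ depending only on $n,\Lambda,\alpha,\theta_1$ as follows. Let $(u,A)$ solve the $\varepsilon$-flow in $Q_1$ with $\varepsilon\le\varepsilon_0$, $|u|\le1$ and $|u(0,0)|^2\le9/10$. Suppose that, for some $\theta\in[\theta_1,\theta_0]$,*
$$\sup_t\int_{B_1}e_\varepsilon\le\Lambda,\qquad \frac1{2\pi}\int_{B_1}k_{\theta^2}(x)\,e_\varepsilon(x,-\theta^2)\,dx\le1+\delta .$$
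*Then, after a rotation, $\{u=0\}$ coincides in $Q_{r_0}$ with the graph of a function $f:Q^m_{r_0}\to\mathbb R^2$, and*
$$|f(0,0)|\le C\varepsilon,\qquad \|f\|_{C^{2,\alpha}}\le C,\qquad |\mathbf v-\mathbf H|\le C\varepsilon^\alpha .$$
*Here the Hölder norm is parabolic, and $\mathbf v,\mathbf H$ are the normal velocity and mean curvature of the graph.*

**Corollary D.** *Let $(u_i,A_i)$ solve the $\varepsilon_i$-flow on an open space-time cylinder, with $\varepsilon_i\to0$, $|u_i|\le1$ and energy bounded uniformly in $i$ and $t$. Suppose that for every $t$ the measures $e_{\varepsilon_i}dx/2\pi$ converge to the area measure of $M_t$, where $(M_t)$ is a smooth, properly embedded mean curvature flow. Then the zero sets converge to this flow in $C^{2,\alpha}_{\rm loc}$ for every $\alpha<1$.*

The static cases of Theorems B and C, and the static multiplicity-one case of Theorem A, are due to [DHP, NW1]. What is new is arbitrary multiplicity, already for critical points, and all the time-dependent statements.

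### Method

De Philippis, Gasparetto and Schulze [DGS] insert convex functions of the height into the monotonicity formula and deduce decay of oscillation. In our setting a weight $\varphi$ produces a term $T:\nabla^2\varphi$, where $T$ is the stress tensor. We have no sign for this term for general convex $\varphi$. However, it vanishes for affine weights and is nonnegative for $|y|^2$, and these weights suffice.

With a cylindrical kernel, the weight $|y|^2$ makes the tilt summable over all scales, whatever the multiplicity (§4). With Huisken's kernel, the two weights give improvement of flatness down to the vortex size (§5).

The refined Modica inequality in Lemma 1 and the cylindrical monotonicity of the excess in §4 are parabolic versions of two ingredients of [NW1]. The latter takes the form of Struwe's formula [Str]. Our use of $|y|^2$ is related to the convexity of the second moment on the vortex moduli space, proved by Li and Orriols [LO]. Section 6 follows White's blow-up scheme [W], with a projection onto translation modes in the spirit of [WW, NW1].

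Besides standard parabolic estimates and Taubes' theorem, we use two known results, both only in §6.

**(N) Nondegeneracy** [St, GS]. At the degree-one vortex on $\mathbb R^2$, the gauge-fixed Hessian $-D_1^2-D_2^2+\mathcal M$, with $\mathcal M$ as in (2.2), is nonnegative. Its $L^2$ kernel is spanned by the two translation modes, and it has a spectral gap above zero.

**(W) White's theorem** [W], in its scale-invariant consequence. There is $\delta_W(n)>0$ such that a nonempty, smooth, properly embedded mean curvature flow $(M_t)_{t\le0}$ in $\mathbb R^n$, with $\int_{M_t}k_\tau(x-x_0)\le1+\delta_W$ for all $x_0,t,\tau$, is a static plane.

## 2. Preliminaries

Indices range as follows: $j,k\in\{1,\dots,n\}$, $l,l'\in\{1,2\}$ and $a,b\in\{3,\dots,n\}$. The index $\mu$ may also be $0$. Define
$$\Phi_k=(D_ku,\ F_{kj}dx^j),\qquad \Phi_0=(\partial_tu,\partial_tA),$$
$$G_{\mu\mu'}=\langle\Phi_\mu,\Phi_{\mu'}\rangle,\qquad T_{jk}=e\,\delta_{jk}-2G_{jk}.$$
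We write $G$ for the spatial matrix $(G_{jk})$, and $F_{zz}$ for the restriction of $F$ to $\mathbb R^m$.

Let $P=\partial_t-\Delta+|u|^2$. Differentiating (1.1) and using $[D_j,D_k]=-iF_{jk}$ gives
$$Pw=|Du|^2,\qquad PF_{jk}=2\langle iD_ju,D_ku\rangle . \tag{2.1}$$
It also shows that each $\Phi_\mu$ solves
$$\mathcal LJ:=\partial_tJ-D_jD_jJ+\mathcal MJ=0, \tag{2.2}$$
where $D$ acts as the ordinary derivative on the one-form component and
$$\mathcal M(\sigma,\omega)=\big((|u|^2-w)\sigma+2i\omega_jD_ju,\ \ |u|^2\omega-2\langle i\sigma,Du\rangle\big).$$
The energy and stress identities are
$$\partial_te=2\partial_kG_{0k}-2|\Phi_0|^2,\qquad \partial_jT_{jk}=-2G_{0k},\qquad e-\operatorname{tr}G=w^2-|F|^2. \tag{2.3}$$

The next three lemmas adapt estimates from [PS, PPS2, NW1].

**Lemma 1.** *Let $R\ge1$. Suppose a solution on $Q_R$ has $|u|\le1$ and $\sup_t\int_{B_R}e\le\Lambda R^m$. Then on $Q_{R/2}$, in any orthonormal coordinates,*
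$$|F_{12}|+|F_{zz}|\le w+\eta,\qquad |F|\le w+\eta,\qquad |Du|\le2w+\eta, \tag{2.4}$$
*where $\eta=C(n,\Lambda)R^{-3}$. Ancient solutions satisfy $|u|\le1$ and (2.4) with $\eta=0$.*

*Proof.* Suppose $\xi\ge0$, $P\xi\le0$ weakly, and $\xi^2\le Ce$. Then $(\partial_t-\Delta)\xi^2+2|u|^2\xi^2\le0$. The mean value inequality gives $\xi^2\le CR^{-2}$ on a slightly smaller cylinder.

Take nested cylinders $Q\subset Q'\subset Q''$ whose radii are distinct fixed fractions of $R$. Testing with a cutoff bounds the average of $|u|^2\xi^2$ on $Q'$ by $CR^{-2}\sup_{Q''}\xi^2$. The average of $w$ is at most $CR^{-1}$, by Cauchy–Schwarz. Since $1=|u|^2+2w$, the mean value inequality gives
$$\sup_Q\xi^2\le CR^{-1}\sup_{Q''}\xi^2 .$$
After four iterations, $\xi\le CR^{-3}$.

Apply this to $\xi=(F_{12}+F_{34}+\cdots-w)^+$. It is a subsolution by (2.1), because $2\langle iD_ju,D_ku\rangle\le|D_ju|^2+|D_ku|^2$. The resulting bound holds on $Q_{3R/4}$ in every constant orthonormal frame. At a given point, put $F_{zz}$ or $F$ in normal form and choose signs. This gives the first two inequalities.

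By (2.2) and Kato's inequality,
$$P|Du|\le(w+2|F|)|Du|\le(3w+2\eta)|Du|.$$
Together with (2.1), this shows that $(|Du|-2w-\eta)^+$ is a subsolution. The third inequality follows after enlarging $\eta$.

For an ancient solution, $v=|u|^2-1$ satisfies $(\partial_t-\Delta)v\le-v^2$ where $v>0$. Compare it on $Q_r(x_0,t_0)$ with
$$C_nr^2(r^2-|x-x_0|^2)^{-2}+(t-t_0+r^2)^{-1}$$
and let $r\to\infty$. This gives $|u|\le1$. Finally let $R\to\infty$ in (2.4). ∎

**Lemma 2.** *If $|u|\le1$ and $|Du|+|F|\le2$ on $Q_2(X)$, then each covariant space-time derivative of $\Phi_\mu$ is bounded on $Q_1(X)$ in terms of $n$ and its order. A sequence of such solutions, on cylinders exhausting $\mathbb R^n\times(-\infty,0]$, subconverges locally smoothly after time-independent gauge transformations.*

*Proof.* By (1.1),
$$[\partial_t-D_jD_j,D_k]\sigma=-2iF_{kj}D_j\sigma-i\langle iu,D_ku\rangle\sigma .$$
Let $U_p=\sum_k|D^p\Phi_k|^2$, so that $U_0$ is bounded. Differentiating (2.2) gives
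$$(\partial_t-\Delta)U_p+2U_{p+1}\le C(1+U_p)$$
wherever $U_0,\dots,U_{p-1}$ are bounded. If $U_p$ is also bounded, this inequality bounds $U_{p+1}$ in $L^1_{\rm loc}$. The next inequality and the mean value inequality then bound $U_{p+1}$ pointwise. Time derivatives and $\Phi_0$ are controlled by the equations.

Choose the gauge $x\cdot A(x,0)=0$. It expresses $A(\cdot,0)$ as a radial integral of $F$. By (1.1), $A$ and then $u$ are locally bounded in every $C^p$. ∎

We use the following form of the maximum principle. If $(\partial_t-\Delta+c_0)\xi\le\beta$ on $B_r(x)\times[t-r,t]$, with constants $c_0>0$ and $\beta\ge0$, then
$$\xi(x,t)\le\beta/c_0+C\exp(-cr)\sup\xi^+. \tag{2.5}$$
It follows by comparison with a sum of exponentials in the coordinates and in time.

Define the **vortex set** $Z=\{w\ge1/20\}=\{|u|^2\le9/10\}$.

**Lemma 3.** *Assume the bounds of Lemma 2 and $|Du|\le2w+1/20$. Outside $Z$ we have $(\partial_t-\Delta+\frac12)|\Phi_\mu|\le0$. If $B_r(x)\times[t-r,t]$ misses $Z$, then*
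$$\Big(w+\sum_\mu|\Phi_\mu|\Big)(x,t)\le C\exp(-cr).$$

*Proof.* Outside $Z$,
$$\langle\mathcal MJ,J\rangle\ge(1-3w-2|Du|)|J|^2\ge\tfrac12|J|^2 .$$
Also $(\partial_t-\Delta+\frac12)w\le|Du|^2$ there. Apply Kato's inequality and (2.5) to $\Phi_\mu$, and then (2.5) to $w$. ∎

In particular, an ancient solution with $Z=\emptyset$ is the vacuum.

## 3. The weighted monotonicity formula

**Proposition 4.** *Let $\rho(x,t)>0$ be smooth and $\varphi\in C_c^2(\mathbb R^n)$. Put $\Xi=\Phi_0+(\partial_k\log\rho)\Phi_k$. Then*
$$\frac d{dt}\int\varphi\rho e=\int\varphi\Big((\partial_t\rho+\Delta\rho)e-2\rho\,G:\nabla^2\log\rho-2\rho|\Xi|^2\Big)-\int\rho\,T:\nabla^2\varphi .$$

*Proof.* By (2.3), the left side equals
$$\int\varphi\,\partial_t\rho\,e-2\partial_k(\varphi\rho)G_{0k}-2\varphi\rho|\Phi_0|^2 .$$
As in [DGS], test the stress identity with $\varphi\nabla\rho-\rho\nabla\varphi$:
$$0=\int\varphi\,T:\nabla^2\rho-\rho\,T:\nabla^2\varphi-2(\varphi\partial_k\rho-\rho\partial_k\varphi)G_{0k}.$$
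Add the two expressions, use $\nabla^2\rho=\rho(\nabla^2\log\rho+\nabla\log\rho\otimes\nabla\log\rho)$, and complete the square. ∎

We also use polynomial weights. This is justified by a cutoff, since the integrands will decay at least exponentially.

For $\rho=k_s(x-x_0)$ at time $t=t_0-s$, the formula becomes
$$\frac d{ds}\int\varphi\rho e=\int\varphi\rho\Big(2|\Xi|^2+\frac{w^2-|F|^2}s\Big)+\int\rho\,T:\nabla^2\varphi . \tag{3.1}$$
The case $\varphi=1$ is the Huisken-type formula of [PPS1, PPS2].

Define
$$g=\sum_a|\Phi_a|^2=\sum_a|D_au|^2+\sum_{l,a}F_{la}^2+2|F_{zz}|^2,\qquad q=g+w^2-|F|^2 .$$
For ancient solutions $q\ge g\ge0$, and (2.3) gives the sign on which the paper rests:
$$T:\nabla^2|y-y_0|^2=2(T_{11}+T_{22})=4q\ge0. \tag{3.2}$$

For an ancient solution and $X=(x_0,t_0)$, set
$$\Theta(X,s)=\frac1{2\pi}\int k_s(x-x_0)\,e(x,t_0-s)\,dx .$$
We allow $t_0>0$, provided $s\ge t_0$. By (3.1), $\Theta(X,s)$ is nondecreasing in $s$. For large $s$,
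$$|k_{s+t_0}(x-x_0)-k_s(x)|\le C_Xs^{-1/2}k_{2s}(x).$$
So by (1.2) the limit $\Theta_\infty$ is finite and independent of $X$. Hence, for all $x_0$, all $t\le0$ and all $\tau,r>0$,
$$\frac1{2\pi}\int k_\tau(x-x_0)e(x,t)\,dx\le\Theta_\infty,\qquad \int_{B_r(x_0)}e(x,t)\,dx\le C\Theta_\infty r^m. \tag{3.3}$$
A planar vortex of degree $N$ has $\Theta_\infty=N$.

## 4. Proof of Theorem A

Constants in this section may depend on $R_0$. By Lemma 3,
$$w+\sum_\mu|\Phi_\mu|\le C\exp(-c|y|). \tag{4.1}$$
For a function $h$, write
$$[h](s)=\int_{\mathbb R^n}k_s(z)\,h(y,z,-s)\,dy\,dz .$$
Here $k_s(z)$ is the heat kernel of $\mathbb R^m$. Proposition 4 with this kernel gives
$$\frac d{ds}[\varphi e]=\big[\varphi(2|\Xi|^2-g/s)\big]+[T:\nabla^2\varphi],\qquad \Xi=\Phi_0-\frac{x_a}{2s}\Phi_a . \tag{4.2}$$

**Step 1: the tilt is summable.** Take $\varphi=|y|^2$ and use (3.2). Splitting the negative term at $|y|^2=s$ gives, for $s\ge1$,
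$$\frac d{ds}[|y|^2e]\ge4[q]-\frac{[|y|^2g]}s\ge3[q]-C\exp(-c\sqrt s).$$
By (4.1), $[|y|^2e]$ is bounded. Therefore
$$\int_1^\infty[g]\,ds\le\int_1^\infty[q]\,ds<\infty. \tag{4.3}$$

**Step 2: the excess controls the tilt.** Let $\Omega=\int_{\mathbb R^2}F_{12}\,dy$. Both $\partial_aF_{12}$ and $\partial_tF_{12}$ are $y$-divergences of components of the $\Phi_\mu$. Hence $\Omega$ is independent of $z$ and $t$. After a reflection, assume $\Omega\ge0$.

Put $w_\pm=w\pm F_{12}\ge0$. Completing squares gives
$$e=F_{12}+\partial_1\langle iu,D_2u\rangle-\partial_2\langle iu,D_1u\rangle+|D_1u+iD_2u|^2+(w_-^2-|F_{zz}|^2)+g .$$
Lemma 1 gives $|F_{zz}|\le w_-$. So the excess $E(s)=[e](s)-\Omega$ satisfies
$$E=\big[|D_1u+iD_2u|^2\big]+\big[w_-^2-|F_{zz}|^2\big]+[g]\ge[g]. \tag{4.4}$$
By (4.2) with $\varphi=1$,
$$E'=2[|\Xi|^2]-[g]/s,\qquad\text{and hence}\qquad (sE)'\ge0. \tag{4.5}$$

**Step 3: $\liminf_{s\to\infty}E(s)=0$.** We use a quantitative form of the argument in [JT] that selects the sign of $F_{12}$.

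By (2.1), $Pw_\pm\ge0$, so $(\partial_t-\Delta+1)w_\pm\ge0$. These functions are bounded, so
$$w_\pm(\cdot,t+1)\ge\exp(\Delta-1)\,w_\pm(\cdot,t). \tag{4.6}$$

Fix $\eta>0$ and $t\le-1$, and suppose $\int w_-(y,z,t)\,dy\ge\eta$. Since $\Omega\ge0$, the same holds for $w_+$. By (4.1) and the uniform Lipschitz bounds, each of $w_\pm(\cdot,t)$ is at least $c_\eta$ on some ball of radius $c_\eta$ within distance $C_\eta$ of $(0,z)$. By (4.6), both are at least $c'_\eta$ at $(y,z,t+1)$ for all $|y|\le1$.

Now $w_+w_-=w^2-F_{12}^2\le q$, and $\int w_-\,dy$ is bounded. So for every $z$ and every $t\le-1$,
$$\int w_-(y,z,t)\,dy\le\eta+C_\eta\int q(y,z,t+1)\,dy .$$
For $s\ge2$ and $|z|\le s$ we have $k_s(z)\le2k_{s-1}(z)$. The mass of $k_s$ on $\{|z|>s\}$ tends to zero. Thus
$$[w_-](s)\le\eta+2C_\eta[q](s-1)+o(1).$$
By (4.3), and since $\eta$ is arbitrary, the mean of $[w_-]$ over $(S,2S)$ tends to zero as $S\to\infty$.

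By (2.4) and (2.1),
$$e\le|Du|^2+2w^2=w+(\partial_t-\Delta)w .$$
Since $[w]=\Omega+[w_-]$, this gives $E\le[w_-]-\frac d{ds}[w_-]$. As $[w_-]$ is bounded, the mean of $E$ over $(S,2S)$ also tends to zero.

**Step 4: conclusion.** Integrate $E'\ge-[g]/s$ from $s$ to $S$, along a sequence $S\to\infty$ with $E(S)\to0$. We obtain
$$sE(s)\le\int_s^\infty[g](s')\,ds'.$$
The right side tends to zero by (4.3). The left side is nonnegative and nondecreasing. Hence $E\equiv0$.

By (4.4), $\Phi_a=0$ for all $a$, and (1.3) holds. By (4.5), $\Phi_0=0$. In the gauge that is radial in $z$ we get $A_a=0$, and $u,A$ are independent of $z$. The planar energy is finite by (4.1). ∎

## 5. Proof of Theorem B

In this section $C$ and $c$ depend only on $n$.

Let $\Theta_*$ be the infimum of $\Theta_\infty$ over all nonvacuum ancient solutions. The degree-one vortex shows that $\Theta_*\le1$. If $X\in Z$, then $w\ge1/40$ on $Q_c(X)$, so $\Theta_*>0$.

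**Lemma 5.** *For every $\delta>0$ there is $L\ge1$ such that $\Theta(X,L^2)\ge\Theta_*-\delta$ for every ancient solution with $\Theta_\infty\le2$ and every $X\in Z$.*

*Proof.* Otherwise take counterexamples with $L\to\infty$ and translate $X$ to the origin. By Lemma 2 and (3.3), they subconverge to an ancient solution with $0\in Z$. By monotonicity, the limit has $\Theta(0,s)\le\Theta_*-\delta$ for all $s$. This contradicts the definition of $\Theta_*$. ∎

Let $\delta=\delta(n)$ be small, to be fixed below. Consider a nonvacuum ancient solution with $\Theta_\infty\le\Theta_*+\delta$. Translate any point of $Z$ to the origin and discard later times. Define
$$h(r)=\min_S\ \sup_{X=(x,t)\in Z}\frac{|S^\perp x|}{(1+d(X)/r)^2}\le r .$$
Here $S$ ranges over linear $m$-planes, and $S^\perp$ is the projection onto the orthogonal complement. We will show that $h$ is bounded.

For $r\ge2L$ put
$$H(\xi,\tau)=\frac1{2\pi}\int k_{\tau r^2}(x-r\xi)\,e(x,-r^2)\,dx,\qquad U=\{|\xi|\le\tfrac12,\ \tfrac34\le\tau\le1\}.$$
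By (3.3), $H\le\Theta_*+\delta$, and its derivatives up to order three are bounded by $C$ for $\frac12\le\tau\le2$.

To $X=(x,t)\in Q_{r/2}$ associate $\hat X=(x/r,\,1+t/r^2)\in U$. If $X\in Z$, then
$$H(\hat X)=\Theta(X,t+r^2)\ge\Theta_*-\delta. \tag{5.1}$$
Taking $X=0$ and using (3.3) to bound the Gaussian tail, we get $\int_{B_{Cr}}e(\cdot,-r^2)\ge cr^m$. Hence $H\ge c$ on $U$.

**Step 1: initial flatness.** By (5.1), $H(\hat X)$ is within $2\delta$ of $\sup H$. Taylor's formula therefore gives
$$|\nabla_{\xi,\tau}H(\hat X)|\le C\sqrt\delta\qquad\text{for }X\in Z\cap Q_{r/2}.$$
Differentiating the kernel gives
$$\nabla_\xi^2H\ge-\frac H{2\tau}I,\qquad \Delta_\xi H=\partial_\tau H-\frac H\tau .$$
So the matrix $W=-2\nabla_\xi^2H(0,1)/H(0,1)$ satisfies $W\le I$ and $\operatorname{tr}W\ge3/2$, for small $\delta$. Its two largest eigenvalues are thus at least $1/(2n)$. Let $S$ be the orthogonal complement of two corresponding eigenvectors.

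Expanding $\nabla_\xi H$ at $(0,1)$ gives, for $X\in Z\cap Q_{r/2}$,
$$|S^\perp x|\le2n|Wx|\le Cr\big(\sqrt\delta+d(X)^2/r^2\big).$$
The resulting bound on $|S^\perp x|$ is trivial when $d(X)\ge r/2$. Hence $h(\lambda r)\le Cr(\sqrt\delta+\lambda^2)$ for $0<\lambda<1$. Taking $\lambda=\delta^{1/4}$ gives
$$h(r)\le C\delta^{1/4}r\qquad(r\ge2L). \tag{5.2}$$

**Step 2: vortex points are close to the barycentre.** Choose coordinates in which $\{y=0\}$ attains $h=h(r)$.

Suppose $|y|>18h(1+|x|/r)^2$. By the definition of $h$, the set $B_{|y|/2}(x)\times[-r^2-|y|/2,-r^2]$ misses $Z$. So $e(x,-r^2)\le C\exp(-c|y|)$. Using (3.3) in the remaining region, we obtain
$$\int|y|^2k_{4r^2}(x)\,e(x,-r^2)\,dx\le C(h+1)^2. \tag{5.3}$$
Define the barycentre
$$Y(\xi,\tau)=\frac1{2\pi H(\xi,\tau)}\int y\,k_{\tau r^2}(x-r\xi)\,e(x,-r^2)\,dx .$$
On $U$, the kernel and its first two derivatives in $(\xi,\tau)$ are bounded by $Ck_{4r^2}(x)$. Hence
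$$\|Y\|_{C^2(U)}\le C(h+1). \tag{5.4}$$

Fix $X_1=(y_1,z_1,t_1)\in Z\cap Q_{r/2}$. Apply (3.1) with centre $X_1$ on the interval $L^2\le s\le t_1+r^2$. On this region consider the nonnegative measure
$$d\nu=\frac\rho{2\pi}\Big(2|\Xi|^2+\frac{w^2-|F|^2}s\Big)dx\,ds .$$
We use three weights.

- The weight $1$ and Lemma 5 show that $\nu$ has mass at most $2\delta$.
- The weight $|y-y_1|^2$, together with (3.2), (5.3) and $|y_1|\le Ch$, gives $\int|y-y_1|^2d\nu\le C(h+1)^2$.
- The affine weight $y-y_1$ gives
$$H(\hat X_1)\big(Y(\hat X_1)-y_1\big)=\int(y-y_1)\,d\nu+O(L).$$
The last term is the value at $s=L^2$, estimated by (3.3).

By Cauchy–Schwarz,
$$|Y(\hat X_1)-y_1|\le C\sqrt\delta\,(h+1)+CL. \tag{5.5}$$

**Step 3: improvement of flatness.** Define the linear map $\Pi x=y-r^{-1}\nabla_\xi Y(0,1)x$. Use (5.5) at $X$ and at $0$, and expand $Y$ using (5.4). For $X\in Z\cap Q_{r/2}$ this gives
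$$|\Pi x|\le C(h+1)\big(\sqrt\delta+d(X)^2/r^2\big)+CL .$$
The same bound holds on the rest of $Z$, by the definition of $h$ and (5.4).

By (5.2), if $\delta$ is small and $r$ is large, then $\Pi$ is within $1/2$ of the projection $x\mapsto y$. So $S'=\ker\Pi$ is an $m$-plane and $|S'^\perp x|\le2|\Pi x|$. Therefore
$$h(\lambda r)\le C(\sqrt\delta+\lambda^2)(h(r)+1)+CL .$$
Fix $\lambda$, and then $\delta$, so that $C(\sqrt\delta+\lambda^2)\le\lambda/2$. For all large $r$ we get $h(r)\le\frac\lambda2h(r/\lambda)+C_1$, with $C_1$ independent of $r$. Iterating $p$ times and using $h(r')\le r'$ gives $h(r)\le2^{-p}r+2C_1$. Hence $h(r)\le2C_1$.

**Step 4: conclusion.** Let $r\to\infty$ along a sequence for which the optimal planes converge to some $S$. Then $Z\subset\{|S^\perp x|\le2C_1\}$, and Theorem A applies.

Thus the original solution is a planar vortex of degree $N\ge1$ up to every time at which $Z$ is nonempty. By continuity this remains true at the supremum $t_*$ of those times. Since $u(\cdot,t_*)$ has a zero, continuity forces $t_*=0$.

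We have shown that every nonvacuum ancient solution with $\Theta_\infty\le\Theta_*+\delta$ is a planar vortex, so that $\Theta_\infty=N\ge1$. It follows that $\Theta_*=1$, and then that $N=1$. Take $\delta_0=\delta$. ∎

## 6. Proof of Theorem C

Fix $\delta$ with $3\delta\le\min(\delta_0,\delta_W)$. It suffices to take an arbitrary sequence of solutions satisfying the hypotheses with $\varepsilon\to0$, and to prove the conclusion with uniform constants along a subsequence. We suppress the index and rescale to solutions of (1.1) on $Q_R$, where $R=1/\varepsilon$. Put $\Gamma=\{u=0\}$.

### 6.1. Structure at the vortex scale

Use (3.1) with a cutoff $0\le\varphi\le1$ that equals $1$ on $B_{R/4}$, is supported in $B_{R/2}$, and has $|\nabla^2\varphi|\le CR^{-2}$. If $|x_0|\le R/8$, then $\rho\le CR^{-m}$ on the support of $\nabla^2\varphi$. Also $\int\rho/s\,dx=4\pi$. Lemma 1 therefore gives, for $t\ge-R^2/4$,
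$$\frac d{dt}\int\varphi\rho e\le C(n,\Lambda)R^{-3}+C(n)\Lambda R^{-2}.$$
Choose $\theta_0\le1/4$ with $C(n)\Lambda\theta_0^2\le\delta$, and integrate from time $-\theta^2R^2$.

At that time, moving the centre of the kernel from the origin to any $X$ with $d(X)\le cR$ changes the integral by at most $\delta$, provided $c=c(n,\Lambda,\theta_1)$ is small. With $R_1=cR$, we obtain
$$\frac1{2\pi}\int_{B_{R/4}}k_\tau(x-x_0)\,e(x,t)\,dx\le1+3\delta\qquad\text{for }(x_0,t)\in Q_{R_1},\ 0<\tau\le R_1^2 . \tag{6.1}$$
Lemma 2 and Theorem B now give:

**(∗)** *The translates of the solutions about any sequence of points of $Z\cap Q_{R_1/2}$ subconverge smoothly, modulo gauge, to a planar vortex of degree one.*

Far enough along the sequence, the following therefore hold uniformly in $Q_{R_1/2}$.

- Every point of $Z$ is at distance less than a fixed $L_0\ge1$ from a point of $\Gamma$ at the same time.
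- $Du$ has real rank two on $\Gamma$, with a uniform lower bound.
- Near $X\in\Gamma$, the set $\Gamma$ is a graph over its spatial tangent plane $S_X$. The graph function tends to zero smoothly on backward cylinders of any fixed size.

For $X\in\Gamma$ define
$$\kappa(X)=\sup_{Q_{L_0}(X)}\Big(|\Phi_0|+\max_{\xi\in S_X,\,|\xi|=1}|\xi_k\Phi_k|\Big).$$
Call $r\le R_1/8$ **admissible** at $X\in\Gamma\cap Q_{R_1/4}$ if both of the following hold:

1. In some orthonormal coordinates centred at $X$, the set $\Gamma$ coincides in $Q_r$ with the graph of a function on $Q_r^m$ satisfying $|\nabla f|\le1$ and $|\nabla^2f|+|\partial_tf|\le1/r$.
2. $\kappa\le1/r$ on $\Gamma\cap Q_r(X)$.

By interpolation, condition 1 implies
$$|\nabla f(X')-\nabla f(X'')|\le C\,d(X'-X'')/r. \tag{6.2}$$
Let $r(X)$ be the supremum of the admissible radii. By (∗), $r(X)\to\infty$ uniformly. We must show that it is comparable to $R$.

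### 6.2. The zero set almost moves by mean curvature

Write $O(r^{-p+})$ for a quantity that is $O(r^{-p+\eta})$ for every $\eta>0$. The Gagliardo–Nirenberg inequalities on unit cylinders give the following principle. For sections we use the local gauges of Lemma 2.

**(I)** *If all derivatives of a quantity are $O(r^{0+})$, and the quantity is $O(r^{-p+})$ in $L^2$ on a unit cylinder, then it and all its derivatives are $O(r^{-p+})$ pointwise there.*

**Lemma 6.** *Suppose $r$ is admissible at $X$ and $r\to\infty$. Write $\Gamma$ near $X$ as the graph of $f$ over $S_X$. Then, uniformly in $X$,*
$$|\mathbf v-\mathbf H|(X)=O(r^{-2+}),\qquad \kappa(X)\le C\sup_{Q^m_{L_0}}\big(|\nabla^2f|+|\partial_tf|\big)+O(r^{-2+}).$$

*Proof.* Take $X=0$ and $S_X=\{y=0\}$. Put $\ell=(\log r)^2$, so that $\exp(-c\ell)$ is smaller than every power of $1/r$. In this proof $\mu\in\{0,3,\dots,n\}$ and $\partial_0=\partial_t$.

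*First-order bounds.* By admissibility and (6.2), $f$ and $\nabla f$ are $O(r^{-1+})$ on the part of $\Gamma$ in $Q_{6\ell}$. Hence on $Z\cap Q_{5\ell}$ we have $|y|\le L_0+1$ and, by condition 2, $\Phi_\mu=O(r^{-1+})$.

By Lemma 3, (2.5) applies to $(|\Phi_\mu|-\sup_{Z\cap Q_{5\ell}}|\Phi_\mu|)^+$. Together with the decay in that lemma, this gives on $Q_{4\ell}$
$$\Phi_\mu=O(r^{-1+}),\qquad w+|\Phi_\mu|+|\Phi_l|\le C\exp(-c|y|). \tag{6.3}$$
The commutation and Bianchi identities give
$$D_a\Phi_l=D_l\Phi_a-(iF_{al}u,\ dF_{al}).$$
Since $F_{al}$ is a component of $\Phi_a$, (I) yields
$$D_a\Phi_l=O(r^{-1+}). \tag{6.4}$$

*Projection onto translations.* Let $\chi(y)$ be a standard cutoff equal to $1$ for $|y|\le\ell$ and supported in $|y|<2\ell$. For $(z,t)\in Q^m_{2\ell}$, define coefficients $p_\mu^l(z,t)$ by requiring that
$$\Psi_\mu=\chi\Phi_\mu+p_\mu^l\,\chi\Phi_l$$
be orthogonal to $\chi\Phi_1$ and $\chi\Phi_2$ in $L^2(dy)$. By (∗) and (6.3), the Gram matrix $K_{ll'}=\int\chi^2G_{ll'}\,dy$ and its inverse are bounded. By (6.3), (6.4) and (I), the quantities $p_\mu$, their derivatives, and $\partial_aK$ are all $O(r^{-1+})$.

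We claim that on each slice
$$\mathcal Q(\Psi_\mu):=\int\Big(\sum_l|D_l\Psi_\mu|^2+\langle\mathcal M\Psi_\mu,\Psi_\mu\rangle\Big)dy\ge c\|\Psi_\mu\|^2. \tag{6.5}$$
At the exact vortex, the $dz$-components decouple and see the strictly positive operator $-\Delta_y+|u|^2$. Together with (N), this gives
$$\mathcal Q(J)\ge c\big(\|J\|^2+\|D_yJ\|^2\big)-C\sum_l\langle J,\Phi_l\rangle_{L^2}^2 .$$
By (∗), the same inequality, with slightly worse constants, eventually holds on our slices for $J$ supported in any fixed disc.

Take a partition $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $\{|y|\le L_1\}$ and $\chi_1=0$ on $\{|y|\ge2L_1\}$. Then
$$\mathcal Q(\Psi_\mu)\ge\mathcal Q(\chi_1\Psi_\mu)+\mathcal Q(\chi_2\Psi_\mu)-CL_1^{-2}\|\Psi_\mu\|^2 .$$
On the support of $\chi_2$ we have $\mathcal M\ge\frac12$. Orthogonality and (6.3) give $|\langle\chi_1\Psi_\mu,\Phi_l\rangle_{L^2}|\le C\exp(-cL_1)\|\Psi_\mu\|$. Fixing $L_1$ large proves (6.5).

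*Second-order bounds.* By (2.2),
$$\mathcal L\Psi_\mu=\big((\partial_t-\Delta_z)p_\mu^l\big)\chi\Phi_l-2\,\partial_ap_\mu^l\,\chi D_a\Phi_l+\text{terms containing derivatives of }\chi .$$
The first term is orthogonal to $\Psi_\mu$. The others are $O(r^{-2+})$, by (6.3), (6.4) and (I). Pair with $\Psi_\mu$, integrate in $y$, and use (6.5) and Young's inequality:
$$(\partial_t-\Delta_z+c)\|\Psi_\mu\|^2\le O(r^{-4+}).$$
By (2.5), $\|\Psi_\mu\|=O(r^{-2+})$ on $Q_\ell^m$. By (I), the same bound holds pointwise.

On $\Gamma$ we have $u=0$, and so $D_\mu u+\partial_\mu f^l\,D_lu=0$, where $D_0=\partial_t$. Thus the first component of $\Psi_\mu$ on $\Gamma$ is $(p_\mu^l-\partial_\mu f^l)D_lu$. Since $D_yu$ is uniformly invertible there,
$$p_\mu-\partial_\mu f=O(r^{-2+}). \tag{6.6}$$
By (I), this also holds for derivatives.

Consequently $\Phi_\mu=-\partial_\mu f^l\,\Phi_l+O(r^{-2+})$ on $Q_{L_0}$. Since $\nabla f(0,0)=0$, the interpolation used for (6.2) gives the bound on $\kappa(X)$.

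Finally, multiply $\partial_jT_{jl}=-2G_{0l}$ by $\chi^2$ and integrate in $y$. Since $\int\chi^2G_{\mu l}\,dy=-K_{ll'}p_\mu^{l'}$, we obtain
$$\partial_a(Kp_a)-Kp_0=O(\exp(-c\ell)).$$
Hence $\partial_ap_a-p_0=O(r^{-2+})$. By (6.6), $\partial_tf-\Delta f=O(r^{-2+})$. At the origin this expression is $\mathbf v-\mathbf H$. ∎

We record two consequences. Suppose a radius comparable to $r\to\infty$ is admissible at every point of a chart of size $r$.

**Schauder estimates.** In the chart,
$$\partial_tf-\gamma^{ab}(\nabla f)\,\partial_{ab}f=\mathcal E,$$
where $\gamma^{ab}$ is the inverse induced metric and $|\mathcal E|\le C|\mathbf v-\mathbf H|$. By Lemma 6 and (I), $\mathcal E$ and its first derivatives are $O(r^{-2+})$.

Rescale parabolically by $1/r$. The right side then has $C^{0,\alpha}$ norm $O(r^{-(1-\alpha)+})$, which tends to zero. The coefficients are uniformly Hölder by (6.2). So the rescaled graphs have uniform interior $C^{2,\alpha}$ bounds, and their limits are smooth mean curvature flows.

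**Energy bounds area.** By (∗), the energy on a large fixed disc in the $y$-plane, centred at $f(z,t)$, approaches the corresponding energy of a tilted planar vortex. Over the whole $y$-plane, that vortex has energy $2\pi$ times the area element of the graph. Fubini's theorem therefore shows that, at each time,
$$\text{every limit of the rescaled energy measures is at least }2\pi\,\mathcal H^m\llcorner(\text{limit graph}). \tag{6.7}$$

### 6.3. The blow-up argument

Let $\mathsf d(X)=R_1/4-d(X)$. We claim that $r(X)/\mathsf d(X)$ is bounded below on $\Gamma\cap\{\mathsf d>0\}$, uniformly along the sequence.

Suppose that the infimum tends to zero along a subsequence. Choose $X_0$ at which the ratio is at most twice its infimum, and put $r_*=r(X_0)$. Then
$$r_*\to\infty,\qquad \mathsf d(X_0)/r_*\to\infty,\qquad r(X)\ge r_*/4\quad\text{on }\Gamma\cap Q_{\mathsf d(X_0)/2}(X_0).$$

Translate $X_0$ to the origin and rescale by $1/r_*$. Each point of the rescaled zero set, in any fixed compact region, has a backward cylinder of uniform size in which the set is a single graph with uniform $C^{2,\alpha}$ bounds. Each such point also continues forward to time zero with bounded speed, because zeros are nondegenerate and $\mathbf v$ is bounded.

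A subsequence therefore converges locally in parabolic $C^2$, with one sheet, to a smooth, properly embedded mean curvature flow on $(-\infty,0]$ that contains the origin. By (6.1) and (6.7), its Gaussian integrals are at most $1+3\delta$. By (W), it is a static plane.

Before rescaling, this means that $\Gamma\cap Q_{4r_*}(X_0)$ is a graph with
$$|\nabla f|=o(1),\qquad |\nabla^2f|+|\partial_tf|=o(1/r_*).$$
Lemma 6 gives $\kappa=o(1/r_*)$ on $\Gamma\cap Q_{2r_*}(X_0)$. So $2r_*$ is admissible at $X_0$. This contradiction proves the claim.

Since $(0,0)\in Z$, there is a zero at time $0$ within distance $L_0$ of the origin. By the claim, a radius $cR$ is admissible at every point of $\Gamma\cap Q_{R_1/8}$. Apply the Schauder estimate in the chart at that zero and scale back by $\varepsilon=1/R$. This gives the graph, the bound $|f(0,0)|\le C\varepsilon$, and the $C^{2,\alpha}$ estimate. Lemma 6 gives $|\mathbf v-\mathbf H|\le C_\eta\varepsilon^{1-\eta}$ for every $\eta>0$. ∎

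**Proof of Corollary D.** By Lemma 3, every point of the space-time track of $(M_t)$ is a limit of points of the vortex sets $Z_i=\{|u_i|^2\le9/10\}$.

Conversely, let $X_i\in Z_i$ converge to an interior point $X$. The Gaussian density of $(M_t)$ at $X$ is $0$ or $1$. After a fixed rescaling, Theorem C therefore applies at $X_i$, with $\theta$ small and chosen so that the time in the Gaussian hypothesis is independent of $i$. The resulting graphs subconverge, and by (6.7) their limit lies in the track of $(M_t)$.

Thus the zero sets converge to the track and are locally single graphs with uniform $C^{2,\alpha'}$ bounds for every $\alpha'<1$. Taking $\alpha'>\alpha$ gives convergence in $C^{2,\alpha}_{\rm loc}$. ∎
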